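\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}

\title{The conformal dimension of fractal percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\re}{Re}
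\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\dimb}{\overline{dim}_B}
\DeclareMathOperator{\Cdimh}{\mathcal{C}dim_H}
\DeclareMathOperator{\Cdimb}{\mathcal{C}\overline{dim}_B}

\begin{document}
\begin{abstract}
We show that the conformal dimension of Mandelbrot's fractal percolation equals, almost surely on non-extinction, the critical exponent of an expected discrete modulus. It vanishes exactly in the totally disconnected phase, is at least one at the connectivity threshold, and increases strictly from there to the ambient dimension. In the plane, with $N\times N$ subdivisions, it equals $2-\frac{\Gamma(1/4)^4}{8\pi^2}\cdot\frac{1-p}{\log N}+o(1-p)$ as the retention probability $p$ tends to one.
\end{abstract}
\maketitle

\section{Introduction}
A homeomorphism $f\colon (X,d_X)\to (Y,d_Y)$ is a \emph{quasisymmetry} if there is a homeomorphism $\eta$ of $[0,\infty)$, called its distortion function, such that
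\begin{equation*}
    \frac{d_Y(f(x),f(y))}{d_Y(f(x),f(z))}\leq \eta\left(\frac{d_X(x,y)}{d_X(x,z)}\right)
\end{equation*}
whenever $x\neq z$. It is a \emph{power quasisymmetry} if one can take $\eta(t)=C\max\{t^\beta,t^{1/\beta}\}$ with $0<\beta\leq 1$. Such a map distorts shapes by a bounded amount at each single scale. The distortion may, however, accumulate over many scales and change the dimension of the space.

\subsection{Conformal dimension}
Pansu \cite{Pansu} turned dimension into a quasisymmetric invariant by minimizing it. The \emph{conformal (Hausdorff) dimension} and the \emph{conformal box dimension} of a compact metric space $X$ are
\begin{equation*}
    \Cdimh X\coloneqq\inf_f\dimh f(X),\qquad \Cdimb X\coloneqq\inf_f\dimb f(X),
\end{equation*}
where $f$ runs over the quasisymmetries defined on $X$; see \cite{MackayTyson} for background. Kovalev \cite{Kovalev} proved that $\Cdimh X$ never lies in $(0,1)$. A space containing a non-degenerate continuum has $\Cdimh X\geq 1$, but the converse fails: Cantor sets can have arbitrarily large conformal dimension \cite{BishopTyson}.

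Closed formulas are rare, and none is known even for the Sierpi\'nski carpet. The general description that is available concerns the variant defined with the Assouad dimension. Following work of Keith and Laakso \cite{KeithLaakso}, Carrasco Piaggio \cite{Carrasco}, and Keith and Kleiner in unpublished work, identified this variant as the critical exponent of a discrete modulus, maximized over all locations and scales; see also \cite{Kigami,Murugan}. Eriksson-Bique \cite{EB} showed that the same exponent gives $\Cdimh X$ when $X$ is quasiself-similar, connected and locally connected.

\subsection{Conformal dimension of random fractals}
For a random set, maximizing over locations and scales picks out the least typical parts of the set. For instance, the fractal percolation in $\R^d$ has a cube as a weak tangent \cite{FMT}, so its conformal Assouad dimension is $d$ for all parameters. The conformal Hausdorff dimension has been found for a few random spaces. Binder, Hakobyan and Li \cite{BHL} proved that it equals the Hausdorff dimension for the Brownian graph. Anttila, Eriksson-Bique and Py\"or\"al\"a \cite{AEP} proved the same for the fat fractal percolation, whose retention probabilities tend to one. Miller and Tian \cite{MT1,MT2} proved that it equals the topological dimension for the Brownian sphere and the Brownian tree. In each of these cases the answer is one of the two trivial bounds.

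For the classical fractal percolation, Rossi and Suomala \cite{RS} raised the question of the almost sure conformal dimension and proved that it is strictly smaller than the Hausdorff dimension. The value has remained undetermined, see the introductions of \cite{BHL,MT1}. Fraser and Tyson \cite[Section 8]{FT} asked related questions on the conformal box dimension. In this paper we identify both dimensions with a critical exponent, for all parameters and in every ambient dimension $d\geq2$, and we use this to describe their dependence on the retention probability.

\section{Fractal percolation}
Fix integers $d,N\geq 2$ and let $N^{-d}<p\leq 1$. Let $Q_0=[0,1]^d$ and let $\D_n=\{N^{-n}(z+Q_0)\colon z\in\mathbb{Z}^d\}$ be the cubes of \emph{level} $n\geq0$. For a family of sets $\mathcal{A}$, write $\mathcal{A}(B)$ for the members of $\mathcal A$ contained in $B$.

Mark each cube of each level $n\geq 1$ as \emph{retained} with probability $p$ and as \emph{discarded} otherwise, independently. For $k\leq n$, let $\E^k_n$ consist of the cubes in $\D_n$ that lie in no discarded cube of level $k+1,\ldots,n$, and put $\E_n=\E_n^0$. The \emph{fractal percolation} is
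\begin{equation*}
    E=E(p)=\bigcap_{n\geq 0}\ \bigcup_{Q\in\E_n(Q_0)}Q.
\end{equation*}
The event $E\neq\varnothing$, called non-extinction, has positive probability. On this event, almost surely, $\#\E_n(Q_0)\to\infty$ and
\begin{equation*}
    \dimh E=\delta(p)\coloneqq d+\frac{\log p}{\log N},
\end{equation*}
see \cite{Hawkes,LyonsPeres}.

\subsection{The critical exponent}
A \emph{chain} is a finite sequence of cubes of one level in which consecutive cubes intersect. Let $Q\in\D_k$, and let $\lambda Q$ denote the concentric cube which is $\lambda$ times as wide. An \emph{$n$-crossing} of $Q$ is a chain in $\E^k_{k+n}(3Q)$ whose first cube meets $Q$ and whose last cube meets $\partial(3Q)$. For $\rho\colon\D_{k+n}\to[0,\infty)$, write $\rho(\gamma)$ for the sum of $\rho$ over the distinct cubes of a chain $\gamma$. We call $\rho$ \emph{admissible} if $\rho(\gamma)\geq1$ for all $n$-crossings $\gamma$ of $Q$. For $s>0$, the discrete modulus and its expectation are
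\begin{equation*}
    M_{s,n}(Q)=\min_{\rho\text{ admissible}}\ \sum_{R\in\D_{k+n}}\rho(R)^s,\qquad \mu_n(s)=\EE M_{s,n}(Q_0).
\end{equation*}
The law of $M_{s,n}(Q)$ does not depend on $Q$. Giving the weight $N^{-n}$ to each cube in $3Q_0$ shows that $\mu_n(s)\leq 3^dN^{(d-s)n}$, so
\begin{equation*}
    s_*(p)\coloneqq\inf\Big\{s>0\colon\lim_{n\to\infty}\mu_n(s)=0\Big\}
\end{equation*}
lies in $[0,d]$. Our first main result is the following.

\begin{theorem}\label{thm:main1}
    Almost surely on non-extinction,
    \begin{equation*}
        \Cdimh E=\Cdimb E=s_*(p),
    \end{equation*}
    and both infima are unchanged if only power quasisymmetries are allowed. Moreover, there is $c_0=c_0(d,N)>0$ such that $\mu_n(s)\geq c_0$ for all $n$ if $s<s_*(p)$, whereas $\mu_n(s)\to0$ exponentially fast if $s>s_*(p)$.
\end{theorem}

The constant $c_0$ is explicit. Thus every true inequality $s_*(p)<s$ is witnessed by finitely many levels of the construction.

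\subsection{The phase transition}
Let $p_c$ be the supremum of those $p$ for which $E$ is almost surely totally disconnected. It satisfies $N^{1-d}\leq p_c<1$. In the plane it is also the threshold for crossing the unit square; see \cite{CCD} and the survey \cite{KT}. Kovalev's theorem gives $\Cdimh E=0$ when $\delta(p)<1$. Our second result shows that the vanishing of the conformal dimension is decided by connectivity alone.

\begin{theorem}\label{thm:main2}
    The function $s_*$ has the following properties.
    \begin{enumerate}
        \item If $p<p_c$ then $s_*(p)=0$, and if $p\geq p_c$ then $s_*(p)\geq1$.
        \item The ratio $s_*(p)/\delta(p)$ is non-decreasing in $p$ and in $d$.
        \item The function $s_*$ is right-continuous.
    \end{enumerate}
    In particular, $s_*$ is strictly increasing on $[p_c,1]$, and
    \begin{equation*}
        s_*(p)\geq \frac{\delta(p)}{\delta(p_c)}>1\qquad\text{for all }p>p_c.
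    \end{equation*}
\end{theorem}

Consequently, if $p\geq p_c$ and $p'<p$, then almost surely a non-empty $E(p)$ admits no quasisymmetric embedding into $E(p')$. In the connected phase, the parameter $p$ can therefore be read off from the quasisymmetry class of a sample. Combined with \cite{RS}, the theorem also shows that for $d=2$ and $p_c<p<1$ the conformal dimension lies strictly between the topological and the Hausdorff dimension.

\subsection{Retention probabilities close to one}
The main deterministic estimate behind the result of \cite{AEP} on fat fractal percolation says that a quasisymmetry cannot lower the dimension by much if the holes are sufficiently small and sparse, depending on its distortion function. Our third result involves no such dependence, and it gives the exact loss to first order.

\begin{theorem}\label{thm:main3}
    Let $d=2$ and fix $N\geq2$. As $p\to1$,
    \begin{equation*}
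        s_*(p)=2-\kappa\,\frac{1-p}{\log N}+o(1-p),\qquad\text{where}\quad\kappa=\frac{\Gamma(1/4)^4}{8\pi^2}=2.188\ldots
    \end{equation*}
    For every $d\geq2$, the difference $d-s_*(p)$ is comparable to $1-p$ as $p\to1$.
\end{theorem}

The Hausdorff dimension has the same expansion with $1$ in place of $\kappa$. The constant $\kappa$ equals $2\pi c^2$, where $c$ is the logarithmic capacity of the unit square. We do not obtain a closed formula for $s_*(p)$ at any fixed $p\in[p_c,1)$, and we leave the following open.

\begin{question}
    Is $s_*(p_c)>1$? Is $s_*$ left-continuous on $(p_c,1)$?
\end{question}

\subsection{On the proofs}
For the upper bound in Theorem \ref{thm:main1}, we build a metric on $E$ by multiplying optimal weights across scales. This strategy comes from \cite{KeithLaakso,Carrasco}, and estimating such products in expectation was used in \cite{MT1}. Since $E$ is neither connected nor uniformly perfect, we give a direct construction, based on partitions of unity.

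The lower bound starts from an idea of Eriksson-Bique \cite{EB}: an efficient cover of $f(E)$ bounds the modulus at one scale by moduli at many smaller scales. In a self-similar space this bound can be iterated. In our setting the cover depends on the same randomness as the smaller moduli, and we have no estimate on the number of scales it uses. We deal with the dependence by passing to a high moment. We deal with the number of scales by using two disjoint regions, both of which every crossing must visit. When the cover is unsatisfactory in the first region, we use the second, which is independent of that failure.

The monotonicity in $p$ in Theorem \ref{thm:main2} is proved by superimposing an independent percolation. This device goes back to Hawkes \cite{Hawkes}. Balka, Buczolich and Elekes \cite{BBE} used it to show that the topological Hausdorff dimension of the planar fractal percolation exceeds one when $p>p_c$.

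Theorem \ref{thm:main3} is a multiscale version of Maxwell's formula for the conductivity of a plate with dilute insulating inclusions. We prove it by constructing potentials and stream functions which stay piecewise affine at each step. The stream functions live on a random version of the fat Cantor sets of \cite{AEP}, which we find by the subtree argument of \cite{CCD,PakesDekking}.

Sections \ref{sec-moduli} and \ref{sec-holes} are deterministic. Section \ref{sec-branching} contains the probabilistic estimates, and Section \ref{sec-proofs} assembles the proofs.

\subsection{Notation}
Distances and diameters in $\R^d$ refer to the maximum norm $\|\cdot\|$. This is a bi-Lipschitz change of metric and affects none of the statements. Gradients are measured in the Euclidean norm $|\cdot|$. For cubes of the same level, $Q\sim Q'$ means $Q\cap Q'\neq\varnothing$. A chain is identified with the union of its cubes when we say that it meets, or is contained in, a set. We write $a\lesssim b$ if $a\leq Cb$, and $a\approx b$ if also $b\lesssim a$; the allowed dependence of $C$ is specified in each proof.

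When $s$ is fixed we write $M_n=M_{s,n}$. For $Q\in\D_k$ we then fix a minimizer $\rho_{Q,n}$ for $M_n(Q)$, chosen as a function of $\E^k_{k+n}(3Q)$. It takes values in $[0,1]$ and vanishes outside $\E^k_{k+n}(3Q)$.

\section{Moduli and quasisymmetries}\label{sec-moduli}
In this section the marks are arbitrary but fixed, $E\neq\varnothing$, and $s>0$. The following observation lets us build admissible functions out of those for smaller cubes.

\begin{lemma}\label{lemma-subchain}
    Let $Q\in\D_k$.
    \begin{enumerate}
        \item A chain in $\E^k_{k+n}$ which meets $Q$ and is not contained in $\inte 3Q$ contains an $n$-crossing of $Q$.
        \item If an $n$-crossing $\gamma$ of $Q$ meets $R\in\D_{k+j}$, where $2\leq j\leq n$, then $\rho_{R,n-j}(\gamma)\geq1$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    For (1), follow the chain, in a suitable direction, from a cube meeting $Q$ to the first cube not contained in $\inte 3Q$. All the cubes visited meet $\inte 3Q$ and hence lie in $3Q$, and the last one meets $\partial(3Q)$. For (2), note that $\diam\gamma\geq N^{-k}>\diam 3R$ and $\E^k_{k+n}\subset\E^{k+j}_{k+n}$, and apply (1) to $R$.
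\end{proof}

\subsection{From moduli to quasisymmetries}\label{sec-metric}
Let $h\geq2$ be the least integer with $N^h\geq8\cdot9^d$. Fix $n\geq0$ and $0<\eps<\frac12$, and put $m=n+h$ and $L=N^m$. For $j\geq1$ and $S\in\D_{jm}$, define
\begin{equation*}
    g(S)=\max_{R\in\D_{jm-n}}\rho_{R,n}(S),\qquad w(S)=\max\Big\{\eps,\ \tfrac12\max_{S'\in\D_{jm}(5S)}g(S')\Big\}.
\end{equation*}
Let $W(S)=w(S_1)\cdots w(S_j)$, where $S_i\in\D_{im}$ is the cube containing $S$, and let $W(Q_0)=1$. Note that $\eps\leq w\leq\frac12$.

\begin{proposition}\label{prop-metric}
    There is a metric $D$ on $E$ such that the identity $(E,\|\cdot\|)\to(E,D)$ is a power quasisymmetry and $\diam_D(S\cap E)\leq CW(S)$ for all $j\geq1$ and $S\in\D_{jm}(Q_0)$. The constant $C$ depends only on $L$ and $\eps$.
\end{proposition}
\begin{proof}
    Implicit constants depend only on $L$ and $\eps$. Let $\V_j=\E_{jm}(Q_0)$. For $S\in\V_j$ with $j\geq1$, let $S^*\in\V_{j-1}$ be the cube containing $S$. For $u\colon\V_j\to\R$, put
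    \begin{equation*}
        \nabla u(S)=\max\{|u(S)-u(S')|\colon S'\in\V_j,\ S'\sim S\}.
    \end{equation*}

    \emph{Step 1: an extension operator.} An $m$-crossing $\gamma$ of a cube in $\D_{(j-1)m}$ meets at least $N^h$ cubes $R$ of level $(j-1)m+h=jm-n$. By Lemma \ref{lemma-subchain}, $\rho_{R,n}(\gamma)\geq1$ for each of them. Since $\sum_R\rho_{R,n}\leq3^dg$, the function $\omega=3^dN^{-h}g$ satisfies $\omega(\gamma)\geq1$. Also $\omega\leq g/(8\cdot 3^d)$.

    For $Q\in\V_{j-1}$ and $S\in\V_j$, let
    \begin{equation*}
        \psi_Q(S)=\max\{0,\,1-\inf_\gamma\omega(\gamma)\},
    \end{equation*}
    where $\gamma$ runs over the chains in $\V_j$ which start at a cube meeting $Q$ and end at $S$. Then $\psi_{S^*}(S)\geq\frac12$, and $|\psi_Q(S)-\psi_Q(S')|\leq\max\{\omega(S),\omega(S')\}$ if $S\sim S'$. By Lemma \ref{lemma-subchain}, $\psi_Q(S)=0$ unless $S\subset\inte3Q$. For $u\colon\V_{j-1}\to\R$, define $Tu\colon\V_j\to\R$ by
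    \begin{equation*}
        Tu(S)=\frac{\sum_{Q\in\V_{j-1}}\psi_Q(S)u(Q)}{\sum_{Q\in\V_{j-1}}\psi_Q(S)}.
    \end{equation*}
    Let $S'\sim S$, possibly $S'=S$. If $\psi_Q(S')>0$, then $S$ meets $\inte3Q$, so $Q\sim S^*$. Hence $Tu(S)$ and $Tu(S')$ are both averages of $u$ over the at most $3^d$ cubes $Q\sim S^*$. For non-zero vectors $a,b$ we have
    \begin{equation*}
        \left\|\frac{a}{\|a\|_1}-\frac{b}{\|b\|_1}\right\|_1\leq\frac{2\|a-b\|_1}{\|a\|_1}.
    \end{equation*}
    The coefficients of the two averages therefore differ in $\ell^1$ norm by at most $4\cdot3^d\max\{\omega(S),\omega(S')\}$. Subtracting the constant $u(S^*)$ from $u$, we obtain
    \begin{equation}\label{eq-T}
        |Tu(S)-u(S^*)|\leq\nabla u(S^*),\qquad \nabla Tu(S)\leq\tfrac12\max_{S'\sim S}g(S')\,\nabla u(S^*).
    \end{equation}

    \emph{Step 2: smoothing the weights.} For $j\geq1$ and $x\in\R^d$, let
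    \begin{equation*}
        \sigma_j(x)=\max\Big\{\eps,\ \tfrac12\max_{S\in\D_{jm}}g(S)\big(1-L^j\dist(x,3S)\big)_+\Big\}.
    \end{equation*}
    Let $\Pi_j=\sigma_1\cdots\sigma_j$ and $\Pi_0=1$. We have $\eps\leq\sigma_j\leq\frac12$ and
    \begin{equation}\label{eq-sigma}
        \tfrac12\max_{S'\sim S}g(S')\leq\sigma_j(x)\leq w(S)\qquad\text{for }x\in S\in\D_{jm}.
    \end{equation}
    The function $\log\sigma_i$ is Lipschitz with constant $L^i/(2\eps)$. Summing over $i\leq j$ gives
    \begin{equation}\label{eq-harnack}
        |\log\Pi_j(x)-\log\Pi_j(y)|\leq\eps^{-1}L^j\|x-y\|.
    \end{equation}

    \emph{Step 3: bump functions.} For each $x\in E$, fix a decreasing sequence of cubes $R_j(x)\in\V_j$ containing $x$; it exists by K\H{o}nig's lemma. Given $k\geq0$ and $Q\in\V_k$, let $u_k$ be the indicator of $\{R\in\V_k\colon R\sim Q\}$, and let $u_j=Tu_{j-1}$ for $j>k$. By \eqref{eq-T} and \eqref{eq-sigma},
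    \begin{equation}\label{eq-grad}
        \nabla u_j(R_j(x))\leq\frac{\Pi_j(x)}{\Pi_k(x)}\nabla u_k(R_k(x)).
    \end{equation}
    By the first inequality in \eqref{eq-T}, the limit $u_Q(x)=\lim_ju_j(R_j(x))\in[0,1]$ exists, and
    \begin{equation}\label{eq-tail}
        |u_Q(x)-u_j(R_j(x))|\leq2\frac{\Pi_j(x)}{\Pi_k(x)}\nabla u_k(R_k(x))\qquad\text{for }j\geq k.
    \end{equation}
    Taking $j=k$ shows that $u_Q(x)=1$ if $R_k(x)=Q$, and that $u_Q(x)=0$ if $x\notin5Q$.

    \emph{Step 4: the metric.} Let $x_Q$ be the centre of $Q$, and define
    \begin{equation*}
        D(x,y)=\sup_{k\geq0}\ \sup_{Q\in\V_k}\Pi_k(x_Q)\,|u_Q(x)-u_Q(y)|.
    \end{equation*}
    For distinct $x,y\in E$, define $j=j(x,y)\geq0$ by $L^{-j-1}\leq\|x-y\|<L^{-j}$, with $j=0$ if $\|x-y\|=1$. Then $R_j(x)\sim R_j(y)$, and $\Pi_i(x)\approx\Pi_i(y)$ for all $i\leq j$ by \eqref{eq-harnack}. We claim that
    \begin{equation}\label{eq-visual}
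        D(x,y)\approx\Pi_{j(x,y)}(x).
    \end{equation}
    For the lower bound take $Q=R_{j+2}(x)$. Then $y\notin5Q$, so $D(x,y)\geq\Pi_{j+2}(x_Q)\gtrsim\Pi_j(x)$.

    For the upper bound, consider $Q\in\V_k$ with $u_Q(x)\neq u_Q(y)$. By symmetry we may assume that $x\in5Q$, so that $\Pi_k(x_Q)\approx\Pi_k(x)$. If $k>j$, the term belonging to $Q$ is $\lesssim\Pi_k(x)\leq\Pi_j(x)$. If $k\leq j$, then \eqref{eq-grad} and \eqref{eq-tail} give
    \begin{equation*}
        |u_Q(x)-u_Q(y)|\leq3\frac{\Pi_j(x)}{\Pi_k(x)}+2\frac{\Pi_j(y)}{\Pi_k(y)}\lesssim\frac{\Pi_j(x)}{\Pi_k(x)}.
    \end{equation*}
    This proves \eqref{eq-visual}. Being a supremum of pseudometrics, $D$ is therefore a metric.

    Let $x,y,z\in E$ with $y,z\neq x$, and put $i=j(x,y)-j(x,z)$. By \eqref{eq-visual}, the ratio $D(x,y)/D(x,z)$ is $\lesssim2^{-i}$ if $i\geq0$, and $\lesssim\eps^i$ if $i<0$. Since $L^{-i}\leq L\|x-y\|/\|x-z\|$, the identity is a power quasisymmetry. Finally, distinct points $x,y\in S\cap E$ with $S\in\D_{jm}$ satisfy $j(x,y)\geq j-1$. Hence $D(x,y)\lesssim\Pi_j(x)\leq W(S)$ by \eqref{eq-sigma}.
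\end{proof}

\subsection{From quasisymmetries to moduli}
We call $Q\in\D_k$ \emph{surrounded} if $\D_k(3Q)\subset\E_k(Q_0)$. For $\tau>0$, we call $Q\in\D_k$ \emph{$\tau$-light} if for every $\eps>0$ there is $\ell\geq2$ such that
\begin{equation}\label{eq-light}
    M_n(Q)\leq\eps\max_{2\leq j\leq\ell}\ \max_{R\in\D_{k+j}(3Q)}N^{-\tau j}M_{n-j}(R)\qquad\text{for all }n\geq\ell.
\end{equation}
Condition \eqref{eq-light} persists when $\ell$ is increased or $\tau$ is decreased. It involves only the marks of cubes in $5Q$ of level greater than $k$.

\begin{proposition}\label{prop-light}
    Suppose that $E$ is totally disconnected, or that $\Cdimh E<s$. Then there is $\tau>0$ such that every surrounded cube is $\tau$-light.
\end{proposition}
\begin{proof}
    Let $Q\in\D_k$ be surrounded, and let $\mathcal{K}$ be the family of continua in $E$ of diameter at least $N^{-k}$. This family is compact in the Hausdorff metric, so its union $Y$ is compact. The $n$-crossings of $Q$ consist of cubes in $\E_{k+n}(Q_0)$. Hence any sequence of $n$-crossings of $Q$ with $n\to\infty$ has a subsequence converging to a member of $\mathcal K$. If $\mathcal K$ is empty, then $M_n(Q)=0$ for large $n$, and $Q$ is $\tau$-light for every $\tau$. This covers the totally disconnected case.

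    Assume now that $\mathcal K\neq\varnothing$. Let $f$ be a quasisymmetry with distortion function $\eta$ and $\dimh f(E)<t<s$, and let $D$ denote the metric of $f(E)$. Choose an integer $b\geq1$ with $\eta(N^{-b})\leq\frac12$, and put
    \begin{equation*}
        \beta=\frac{\log2}{b\log N},\qquad\tau=\frac{\beta(s-t)}2.
    \end{equation*}
    Note that $\tau$ does not depend on $Q$. Implicit constants below may depend on $d,N,s,t,f$ and $Q$. For a cube $R$, let $k+j(R)$ be its level, and put $U_R=E\cap\inte3R$ and $\Delta_R=\diam f(U_R)$.

    Suppose that $j(R)\geq2$ and that $R$ contains a point $x\in Y$. By connectedness there are $y_i\in E$ with $\|x-y_i\|=N^{-k-i}$ for all $i\geq1$. They satisfy $D(f(x),f(y_{i+b}))\leq\frac12D(f(x),f(y_i))$, and therefore
    \begin{equation}\label{eq-holder}
        \Delta_R\leq2\eta(2)D(f(x),f(y_{j(R)}))\lesssim N^{-\beta j(R)}.
    \end{equation}

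    Let $\eps>0$. Cover $Y$ by countably many non-empty sets $A_i\subset Y$ with $\diam A_i<N^{-k-2}$ and $\sum_i(\diam f(A_i))^t<\eps$, and pick $x_i\in A_i$. If $A_i$ is not a singleton, let $R_i$ be a cube containing $x_i$ with $N^{-1}\diam R_i\leq\diam A_i<\diam R_i$. Then $j(R_i)\geq2$ and $A_i\subset U_{R_i}$. Since $A_i$ has a point at distance at least $\frac13\diam A_i$ from $x_i$, we get $\Delta_{R_i}\leq2\eta(6N)\diam f(A_i)$. If $A_i$ is a singleton, let $R_i\ni x_i$ be so small that $j(R_i)\geq2$ and $\Delta_{R_i}^t\leq2^{-i}\eps$. By compactness, there is a finite set $\mathcal R$ of these cubes such that the sets $U_R$, $R\in\mathcal R$, cover $Y$. By \eqref{eq-holder},
    \begin{equation}\label{eq-cover}
        \sum_{R\in\mathcal R}N^{2\tau j(R)}\Delta_R^s\lesssim\sum_{R\in\mathcal R}\Delta_R^t\lesssim\eps.
    \end{equation}

    Let $c=\inf_{K\in\mathcal K}\diam f(K)>0$. For each $K\in\mathcal K$, connectedness implies that the sum of $\Delta_R$ over those $R\in\mathcal R$ for which $\inte3R$ meets $K$ is at least $c$. There is $\ell\geq\max_{R\in\mathcal R}j(R)$ such that the same is true with $K$ replaced by any $n$-crossing of $Q$ with $n\geq\ell$. Otherwise a sequence of counterexamples would converge to some $K\in\mathcal K$, and every open set meeting $K$ would meet all but finitely many of them, a contradiction.

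    For $n\geq\ell$, define
    \begin{equation*}
        \rho=\frac1c\sum_{R\in\mathcal R}\ \sum_{R'\in\D_{k+j(R)}(3R\cap3Q)}\Delta_R\,\rho_{R',n-j(R)}.
    \end{equation*}
    An $n$-crossing of $Q$ which meets $\inte3R$ has a cube inside one of the cubes $R'$ of the inner sum. Thus $\rho$ is admissible by Lemma \ref{lemma-subchain}. For given $S\in\D_{k+n}$ and $j$, at most $9^d$ pairs $(R,R')$ with $j(R)=j$ contribute to $\rho(S)$. Since $\sum_jN^{-\tau j/s}<\infty$, this gives
    \begin{equation*}
        \rho(S)\lesssim\max_{R,R'}N^{\tau j(R)/s}\Delta_R\,\rho_{R',n-j(R)}(S).
    \end{equation*}
    Raising to the power $s$, summing over $S$ and using \eqref{eq-cover}, we get
    \begin{equation*}
        M_n(Q)\lesssim\sum_{R,R'}N^{\tau j(R)}\Delta_R^s\,M_{n-j(R)}(R')\lesssim\eps\max_{R,R'}N^{-\tau j(R)}M_{n-j(R)}(R').
    \end{equation*}
    The implicit constants do not depend on $\eps$ or $n$, so $Q$ is $\tau$-light.
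\end{proof}

\section{Square holes in the plane}\label{sec-holes}
In this section $d=2$. We prepare the test functions for Theorem \ref{thm:main3}. Cut each square of $\D_n$ into two triangles along its diagonal of slope one. Let $\cP_n$ be the space of continuous functions which are affine on each of these triangles, and note that $\cP_n\subset\cP_{n+1}$. Put $P_0=[1,2]\times[0,1]$.

\begin{lemma}\label{lemma-energy}
    Let $u,v\in\cP_n$ and $2\leq q\leq3$, and put $s=q/(q-1)$.
    \begin{enumerate}
        \item If $u=0$ on $Q_0$ and $u=1$ on $\partial(3Q_0)$, then
        \begin{equation*}
            M_{2,n}(Q_0)\leq6\sum_{R\in\E_n(3Q_0)}\int_R|\nabla u|^2.
        \end{equation*}
        \item If $v=0$ on the bottom side of $P_0$, $v=1$ on its top side, and $v$ is constant on each square in $\D_n(P_0)\setminus\E_n$, then
        \begin{equation*}
            1\leq 6\,M_{s,n}(Q_0)^{q-1}N^{-n(q-2)}\int_{P_0}|\nabla v|^q.
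        \end{equation*}
    \end{enumerate}
\end{lemma}
\begin{proof}
    For any $v\in\cP_n$ and $R\in\D_n$, the oscillation of $v$ on $R$ satisfies
    \begin{equation*}
        (\osc_Rv)^q\leq\big(\sqrt2N^{-n}\max_R|\nabla v|\big)^q\leq6N^{-n(q-2)}\int_R|\nabla v|^q.
    \end{equation*}
    In (1), the function $R\mapsto\osc_Ru$ on $\E_n(3Q_0)$ is admissible, which gives the claim.

    In (2), let $t\in(0,1)$ be different from the values of $v$ at the vertices in $P_0$. The set $\{v=t\}$ separates the top of $P_0$ from its bottom, so it contains a path in $P_0$ joining the two vertical sides. The squares of $\D_n(P_0)$ meeting this path belong to $\E_n$, and they contain an $n$-crossing of $Q_0$. Hence, for admissible $\rho$, the sum of $\rho(R)$ over those $R\in\D_n(P_0)$ with $t\in v(R)$ is at least one. Integrating over $t$ gives $1\leq\sum_{R\in\D_n(P_0)}\rho(R)\osc_Rv$, and H\"older's inequality completes the proof.
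\end{proof}

\subsection{A single hole}
The constant $\kappa$ enters through the next lemma. The underlying computation is classical, compare \cite{PolyaSzego}.

\begin{lemma}\label{lemma-corrector}
    Let $0<\theta<\frac12$. There are an integer $a\geq1$, a number $q_0\in(2,3]$, and functions $\varphi^+_\xi,\varphi^-_\xi\in\cP_a$, linear in $\xi\in\R^2$ and vanishing outside $(2a+1)Q_0$, such that $\xi\cdot x+\varphi^-_\xi(x)$ is constant on $Q_0$ and
    \begin{align}
        \int_{\R^2}\big(\mathbf 1_{\R^2\setminus Q_0}|\xi+\nabla\varphi^+_\xi|^2-|\xi|^2\big)&\leq-(\kappa-\theta)|\xi|^2,\label{eq-plus}\\
        \int_{\R^2}\big(|\xi+\nabla\varphi^-_\xi|^q-|\xi|^q\big)&\leq(\kappa+\theta)|\xi|^q\qquad\text{for }2\leq q\leq q_0.\label{eq-minus}
    \end{align}
\end{lemma}
\begin{proof}
    Use a complex coordinate $z$ centred at the centre of $Q_0$, and let $\Omega=\R^2\setminus Q_0$. By the fourfold symmetry, the normalized conformal map of $\{|w|>1\}$ onto $\Omega$ has the form
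    \begin{equation*}
        F(w)=cw+\sum_{k\geq3}b_kw^{-k},\qquad c>0.
    \end{equation*}
    The Schwarz--Christoffel formula gives $F'(w)=c(1+w^{-4})^{1/2}$. The side length of the square is therefore $1=c\int_{-\pi/4}^{\pi/4}(2\cos2t)^{1/2}\,dt$. This gives $c=\Gamma(1/4)^2/(4\pi^{3/2})$ and $2\pi c^2=\kappa$. By the area theorem, $\pi(c^2-\sum_kk|b_k|^2)=\area(Q_0)=1$.

    Define harmonic functions on $\Omega$, real-linear in $\xi\in\mathbb C$, by
    \begin{equation*}
        h_\xi^\pm(F(w))=\re\Big(\pm\frac{c\xi}w-\bar\xi\sum_{k\geq3}b_kw^{-k}\Big).
    \end{equation*}
    Then $\xi\cdot z+h^\pm_\xi(z)=c\re(\bar\xi w\pm\xi/w)$ for $z=F(w)$. By homogeneity it is enough to consider $|\xi|=1$. Conformal invariance gives
    \begin{equation*}
        \int_\Omega|\nabla h^\pm_\xi|^2=\pi\Big(c^2+\sum_{k\geq3}k|b_k|^2\Big)=\kappa-1.
    \end{equation*}

    The function $\re(\bar\xi w+\xi/w)$ has zero normal derivative on the unit circle. Hence $\int_\Omega(\xi+\nabla h_\xi^+)\cdot\nabla\varphi=0$ for every compactly supported Lipschitz function $\varphi$ on $\R^2$. With $\varphi$ in place of $\varphi_\xi^+$, the left side of \eqref{eq-plus} thus equals
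    \begin{equation*}
        -1+\int_\Omega\big(|\nabla\varphi|^2-2\nabla h^+_\xi\cdot\nabla\varphi\big)=-\kappa+\int_\Omega|\nabla(\varphi-h^+_\xi)|^2.
    \end{equation*}
    The function $\re(\bar\xi w-\xi/w)$ vanishes on the unit circle. Hence $h^-_\xi$ extends continuously by $-\xi\cdot z$ on $Q_0$, and then $\int_{\R^2}|\nabla h^-_\xi|^2=\kappa$. For $q=2$, the left side of \eqref{eq-minus} equals $\int_{\R^2}|\nabla\varphi^-_\xi|^2$.

    We now approximate $h^\pm_\xi$ in Dirichlet norm by compactly supported functions in $\bigcup_a\cP_a$, keeping the values of $h_\xi^-$ on $Q_0$. As $h_\xi^\pm(z)=O(1/|z|)$, cutting off at a large radius makes an arbitrarily small error. After this, $h^+_\xi$ is a limit in $W^{1,2}(\Omega)$ of functions in $C_c^\infty(\R^2)$. Likewise, after subtracting a compactly supported function in $\cP_0$ which equals $-\xi\cdot z$ on $Q_0$, the function $h^-_\xi$ is a limit of functions in $C^\infty_c(\Omega)$. Finally, these smooth functions are approximated by their interpolants in $\cP_a$ for large $a$.

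    Do this for $\xi=1$ and $\xi=i$, extend linearly, and increase $a$ until the supports lie in $(2a+1)Q_0$. This gives \eqref{eq-plus}, and also \eqref{eq-minus} for $q=2$ with $\theta/2$ in place of $\theta$. The left side of \eqref{eq-minus} is jointly continuous in $(\xi,q)$, so a suitable $q_0$ exists.
\end{proof}

\subsection{Many holes}\label{sec-many}
Fix $\theta$, $a$ and $q_0$ as in Lemma \ref{lemma-corrector}, and an integer $m\geq a+3$. For $P\in\D_{jm}$, let
\begin{equation*}
    \cH(P)=\bigcup_{i=1}^m\D_{jm+i}(P),\qquad B=\#\cH(P),
\end{equation*}
and say that the squares in $\D_{jm+i}(P)$ have \emph{depth} $i$. We call $H\in\cH(P)$ \emph{central} if its depth is at most $m-a$ and $(2a+1)H$ lies in one of the two triangles of $P$. The non-central squares of depth $i\leq m-a$ lie near the sides of these triangles, and they cover a proportion $O(aN^{-i})$ of $P$. Hence there is a constant $A$, depending on $a$ but not on $m$, such that
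\begin{equation}\label{eq-noncentral}
    \sum_{H\in\cH(P)\text{ not central}}\area(H)\leq A\area(P).
\end{equation}
The gradient of $u\in\cP_{jm}$ is constant on each of the two triangles, so
\begin{equation}\label{eq-central}
    (m-2A)\int_P|\nabla u|^q\leq\sum_{H\in\cH(P)\text{ central}}\int_H|\nabla u|^q\leq m\int_P|\nabla u|^q.
\end{equation}
If $H=z+rQ_0$ is central and $\nabla u=\xi$ on $H$, then \emph{inserting $\varphi^\pm$ at $H$} means adding $r\varphi^\pm_\xi((x-z)/r)$ to $u(x)$. The result lies in $\cP_{(j+1)m}$, and it differs from $u$ only in the interior of the triangle containing $H$.

The next lemma makes a function constant on a sparse family of holes in arbitrary position. All functions in it are restricted to the strip $\Sigma=[1,2]\times\R$.

\begin{lemma}\label{lemma-flatten}
    Let $2\leq q\leq q_0$, and let $v\in\cP_{jm}$ satisfy $\int_\Sigma|\nabla v|^q<\infty$. Let $\mathcal G\subset\D_{jm}(\Sigma)$ be finite, and for each $P\in\mathcal G$ let $H_P\in\cH(P)$ have depth at least $3$. Call $P\in\mathcal G$ isolated if it meets no other member of $\mathcal G$. Then there is $v'\in\cP_{(j+1)m}$ which is constant on each $H_P$, agrees with $v$ on each square of $\D_{jm}(\Sigma)$ on which $v$ is constant, and satisfies
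    \begin{equation*}
        \int_\Sigma|\nabla v'|^q\leq\int_\Sigma|\nabla v|^q+\sum_{P\in\mathcal G}X_P,
    \end{equation*}
    where
    \begin{equation*}
        X_P=\begin{cases}
            (\kappa+\theta)\int_{H_P}|\nabla v|^q&\text{if $P$ is isolated and $H_P$ is central,}\\[3pt]
            C\frac{\area(H_P)}{\area(P)}\int_{3P\cap\Sigma}|\nabla v|^q&\text{if $P$ is isolated and $H_P$ is not central,}\\[3pt]
            CN^{3m}\int_{3P\cap\Sigma}|\nabla v|^q&\text{if $P$ is not isolated,}
        \end{cases}
    \end{equation*}
    and $C$ is an absolute constant.
\end{lemma}
\begin{proof}
    Rescale so that the squares of $\D_{jm}$ become the unit squares of the integer grid. Call the triangulation of level $(j+1)m$ the fine one. Each $H_P$ now has side at most $\frac18$. Let $G_P=\max_{3P\cap\Sigma}|\nabla v|$, so that $G_P^q\leq2\int_{3P\cap\Sigma}|\nabla v|^q$.

    For a continuum $K\subset\Sigma$ of diameter less than one, define a point $z_K\in\Sigma$ as follows. Each coordinate of $z_K$ is the integer in the corresponding projection of $K$ if there is one, and any point of that projection otherwise. Then every unit square that meets $K$ contains $z_K$.

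    If $P$ is isolated and $H_P$ is central, insert $\varphi^-$ at $H_P$. By \eqref{eq-minus} this adds at most $X_P$ to the integral. It changes nothing if $v$ is constant on $P$.

    Suppose that $P$ is isolated and that $H=H_P$ is not central. Let $r$ be the side of $H$, and add to $v$ the fine interpolant of
    \begin{equation*}
        x\mapsto\big(1-r^{-1}\dist(x,H)\big)_+\big(v(z_H)-v(x)\big).
    \end{equation*}
    The sum is constant on $H$. The added function vanishes outside $\inte3H$, and since $z_H\in H$, its gradient is at most an absolute constant times $G_P$. This gives the stated $X_P$. A unit square on which $v$ is constant either contains $z_H$, or misses $H$ and hence $\inte3H$. In both cases $v$ is unchanged on it.

    Finally, let $K$ be a component of the union of the squares $H_P$ with $P$ not isolated. Five of these squares cannot have a connected union: its diameter would be at most $\frac58$, so five unit squares would have a common point. Hence $\diam K\leq\frac12$. For each such $K$, change the value of $v$ at the fine vertices in $K$ to $v(z_K)$, and interpolate. The new function is constant on $K$. A unit square which contains one of these vertices also contains $z_K$. Thus nothing changes on the unit squares where $v$ is constant, and the change at a vertex in $H_P$ is at most $\sqrt2G_P$. Given an affected fine triangle, take its vertex with the largest change, and $P$ such that $H_P$ contains this vertex. The triangle lies in $3P$, and the new gradient on it is at most an absolute constant times $N^mG_P$. As $q\leq3$, this gives the stated $X_P$.

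    The modification caused by $H_P$ takes place within distance $\frac18$ of $P$. Thus the modification for an isolated square overlaps no other one, and the bounds add up.
\end{proof}

\section{Branching processes and expected moduli}\label{sec-branching}
From now on the marks are random.

\subsection{Decay of the expected modulus}
Fix $s>0$. Let $h$ be as in Section \ref{sec-metric}, and put $c_0=(25N^h)^{-d}$.

\begin{proposition}\label{prop-finite}
    If $\mu_n(s)<c_0$ for some $n$, then almost surely on non-extinction there is a power quasisymmetry $f$ on $E$ with $\dimb f(E)\leq s$.
\end{proposition}
\begin{proof}
    We use the notation of Section \ref{sec-metric} with this $n$. Choose $\eps$ so small that $\lambda\coloneqq L^d\eps^s+\mu_n(s)/c_0<1$. For $Q\in\D_{(j-1)m}$,
    \begin{equation*}
        \sum_{S\in\D_{jm}(Q)}w(S)^s\leq L^d\eps^s+5^d\sum_{S\in\D_{jm}(3Q)}g(S)^s\leq L^d\eps^s+5^d\sum_{R\in\D_{jm-n}(5Q)}M_n(R).
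    \end{equation*}
    The last sum has $(5N^h)^d$ terms, so the right side has expectation $\lambda$. It depends only on the marks of levels greater than $(j-1)m$, and is therefore independent of $W(Q)$. By induction, $\EE\sum_{S\in\D_{jm}(Q_0)}W(S)^s\leq\lambda^j$. Hence, almost surely,
    \begin{equation*}
        Z\coloneqq\sum_{j\geq0}\ \sum_{S\in\D_{jm}(Q_0)}W(S)^s<\infty.
    \end{equation*}
    For $0<r<1$, the maximal cubes $S\in\bigcup_j\D_{jm}(Q_0)$ with $W(S)\leq r$ cover $Q_0$, because $w\leq\frac12$. Each of them has $W(S)>\eps r$, so there are at most $Z(\eps r)^{-s}$ of them. By Proposition \ref{prop-metric}, their intersections with $E$ have $D$-diameter at most $Cr$. Thus $\dimb(E,D)\leq s$.
\end{proof}

The next proposition turns the qualitative property of lightness into an exponential estimate.

\begin{proposition}\label{prop-decay}
    Suppose that for some $\tau>0$ the cube $Q_0$ is almost surely $\tau$-light. Then $\mu_n(s)\to0$ exponentially fast.
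\end{proposition}
\begin{proof}
    Let $\mathcal A=\D_2(Q_0)$, and let $\mathcal B$ consist of the cubes in $\D_2(3Q_0)$ which meet $\partial(3Q_0)$. Both families have at most $K=(3N^2)^d$ members. Every $(n+2)$-crossing of $Q_0$ meets a cube of each family. By Lemma \ref{lemma-subchain}, both $\max_{Q\in\mathcal A}\rho_{Q,n}$ and $\max_{Q\in\mathcal B}\rho_{Q,n}$ are admissible, and so
    \begin{equation}\label{eq-twoshells}
        M_{n+2}(Q_0)\leq\min\Big\{\sum_{Q\in\mathcal A}M_n(Q),\ \sum_{Q\in\mathcal B}M_n(Q)\Big\}.
    \end{equation}

    Choose $r\geq1$ with $\tau r\geq d+1$, and then $\eps>0$ with $3^d(K\eps)^r\leq\frac14$. Let $G$ be the event that \eqref{eq-light} holds, with this $\eps$ and a given $\ell$, for all $Q\in\mathcal A$. By scaling, every cube is almost surely $\tau$-light. We can therefore fix $\ell$ so large that $K^r\PP(G^c)\leq\frac14$.

    The event $G$ depends only on the marks of cubes in $[-\frac12,\frac32]^d$. For $Q\in\mathcal B$, the cube $3Q$ is disjoint from the interior of this set. Hence $G$ is independent of the second sum in \eqref{eq-twoshells}. Put $a_n=\EE[M_n(Q_0)^r]<\infty$. We use the first sum in \eqref{eq-twoshells} on $G$ and the second on $G^c$, and we bound the $r$th power of the maximum in \eqref{eq-light} by the sum of the $r$th powers. For $n\geq\ell$ this gives
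    \begin{equation*}
        a_{n+2}\leq(K\eps)^r\sum_{j=2}^\ell3^dN^{(d-\tau r)j}a_{n-j}+K^r\PP(G^c)a_n\leq\frac12\max_{n-\ell\leq i\leq n}a_i.
    \end{equation*}
    By induction, $a_n\leq C2^{-n/(\ell+2)}$ for some constant $C$. Since $\mu_n(s)\leq a_n^{1/r}$, the proof is complete.
\end{proof}

\begin{lemma}\label{lemma-zeroone}
    Let $\tau>0$. If $\PP(Q_0\text{ is $\tau$-light})<1$, then almost surely on non-extinction some surrounded cube is not $\tau$-light.
\end{lemma}
\begin{proof}
    For each $P\in\D_k$, choose $Q_P\in\D_{k+3}$ with $5Q_P\subset P$. Consider the event that all subcubes of $P$ of levels $k+1$, $k+2$ and $k+3$ are retained and $Q_P$ is not $\tau$-light. It depends only on the marks of the proper subcubes of $P$, and its probability $\alpha$ is positive and independent of $P$ and $k$. If it occurs for some $P\in\E_k(Q_0)$, then $Q_P$ is surrounded. Put $Z_k=\#\E_k(Q_0)$. The probability that $E\neq\varnothing$ and all surrounded cubes are $\tau$-light is thus at most $\EE[(1-\alpha)^{Z_k}\mathbf 1_{\{Z_k>0\}}]$. This tends to zero, since almost surely $Z_k$ either vanishes eventually or tends to infinity.
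\end{proof}

\subsection{A random fat Cantor set}
Let $d=2$, and recall the notation of Section \ref{sec-many}. We need a subset of the percolation in $P_0$ with at most one hole per square in each generation, and we need to control the distribution of these holes.

\begin{lemma}\label{lemma-fat}
    Let $C_1=2(N^2+N^4)$, and let $\eps=1-p$ be small enough depending on $N$ and $m$. There is an event $G$ with $\PP(G)\geq\frac12$ on which there are random families $\F_j\subset\E_{jm}(P_0)$, with $\F_0=\{P_0\}$, such that the following hold.
    \begin{enumerate}
        \item Each $P\in\F_j$ is assigned at most one square $H_P\in\cH(P)$, of depth at least $3$, called its defect. The family $\F_{j+1}$ consists of the squares of $\D_{(j+1)m}$ which lie in some $P\in\F_j$ but not in its defect.
        \item Given $G$ and the defects of the squares in $\F_0,\ldots,\F_{j-1}$, the defects of the squares $P\in\F_j$ are independent. For each $H\in\cH(P)$, the conditional probability that $H_P=H$ is at most $4C_1\eps$. It is at most $\eps/(1-C_1\eps)$ if $H$ has depth less than $m$.
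    \end{enumerate}
\end{lemma}
\begin{proof}
    We define $i$-bad squares in $\bigcup_j\D_{jm}$ by induction on $i$. No square is $0$-bad. An \emph{$i$-defect} of $P$ is a square $H\in\cH(P)$ of depth at least $3$ which is discarded, or which has depth $m$ and is $i$-bad. The square $P$ is \emph{$(i+1)$-bad} if it has at least two $i$-defects, or a discarded subsquare of depth $1$ or $2$. These properties persist as $i$ increases. A square is \emph{bad} if it is $i$-bad for some $i$, and \emph{good} otherwise. A \emph{defect} is an $i$-defect for some $i$. Thus $P$ is good exactly when it has at most one defect and all its subsquares of depths $1$ and $2$ are retained.

    Whether a square is $i$-bad depends only on the marks of its proper subsquares. Hence the events that $H$ is an $i$-defect of $P$ are independent for distinct $H\in\cH(P)$, and the same holds for defects. The probability $\alpha_i$ of being $i$-bad therefore satisfies
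    \begin{equation*}
        \alpha_0=0,\qquad\alpha_{i+1}\leq\tfrac12C_1\eps+B^2(\eps+\alpha_i)^2.
    \end{equation*}
    For small $\eps$, induction gives $\alpha_i\leq C_1\eps\leq\frac12$. The probability $\alpha$ of being bad satisfies the same bound.

    Let $G$ be the event that $P_0$ is good, and define $\F_j$ by the rule in (1). Suppose that $P$ is good and that a square $P'$ of depth $m$ does not lie in its defect. Then $P'$ is good, and all members of $\cH(P)$ containing $P'$ are retained. So the construction can be continued, and $\F_j\subset\E_{jm}$.

    The event that $P$ is good with a prescribed defect, or with none, is an intersection of independent events, one for each member of $\cH(P)$. For $P'$ as above, the only condition it puts on the proper subsquares of $P'$ is that $P'$ is good. By induction, under the conditioning in (2) the marks inside distinct squares $P\in\F_j$ are independent, and in each $P$ they are conditioned only on $P$ being good. The conditional probability that $H_P=H$ is thus at most $\eps/(1-\alpha)$ if the depth of $H$ is less than $m$, and at most $(\eps+\alpha)/(1-\alpha)\leq4C_1\eps$ in all cases.
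\end{proof}

\section{Proofs of Theorems \ref*{thm:main1}, \ref*{thm:main2} and \ref*{thm:main3}}\label{sec-proofs}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
    Suppose that $\mu_n(s)$ does not tend to zero exponentially fast. By Proposition \ref{prop-decay} and Lemma \ref{lemma-zeroone}, almost surely on non-extinction there is, for each integer $i\geq1$, a surrounded cube which is not $(1/i)$-light. Proposition \ref{prop-light} then gives
    \begin{equation}\label{eq-lower}
        \Cdimh E\geq s\quad\text{almost surely on non-extinction.}
    \end{equation}
    This applies to all rational $s\in(0,s_*(p))$, so $\Cdimh E\geq s_*(p)$.

    Next, apply Proposition \ref{prop-finite} along a sequence of exponents which converges to $s_*(p)$ and for which $\mu_n\to0$. This gives $\Cdimb E\leq s_*(p)$, using only power quasisymmetries. As $\dimh\leq\dimb$, the first assertion follows.

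    Given the first assertion, Proposition \ref{prop-finite} shows that $\mu_n(s)\geq c_0$ for all $n$ when $s<s_*(p)$. When $s>s_*(p)$, \eqref{eq-lower} fails, so $\mu_n(s)$ decays exponentially.
\end{proof}

The remaining proofs use the following inequality. Let $0<t<s$, and let $\rho$ be the minimizer for $M_{s,n}(Q_0)$. It is supported on $\E_n(3Q_0)$, whose expected cardinality is $3^dN^{\delta(p)n}$. H\"older's inequality gives
\begin{equation}\label{eq-interpolate}
    \EE\sum_R\rho(R)^t\leq3^d\mu_n(s)^{t/s}N^{\delta(p)(1-t/s)n}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
    We begin with (2). Let $s>s_*(p)$, let $\rho$ be as above, and write $\delta=\delta(p)$. Primes refer to a second model, in which either $p$ is replaced by $p'<p$, or $d\geq3$ is replaced by $d-1$. In both cases we assume that $\delta'>0$. Put $t=s\delta'/\delta$. We claim that
    \begin{equation}\label{eq-thin}
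        \mu'_n(t)\leq N^{(\delta'-\delta)n}\,\EE\sum_R\rho(R)^t.
    \end{equation}

    In the first case, construct the second model by keeping each retained mark with probability $p'/p$, independently. The restriction of $\rho$ to $\E'_n$ is admissible for the second model. Given the original marks, each cube of $\E_n$ belongs to $\E'_n$ with probability $(p'/p)^n=N^{(\delta'-\delta)n}$. This proves \eqref{eq-thin}.

    In the second case $\delta'=\delta-1$. For each of the $N^n$ intervals $I\subset[0,1]$ of level $n$, the family $\{R\colon R\times I\in\E_n\}$ has the law of $\E'_n$. Taking products with $I$ turns its $n$-crossings of $[0,1]^{d-1}$ into $n$-crossings of $Q_0$. Hence $R\mapsto\rho(R\times I)$ is admissible, and summing over $I$ proves \eqref{eq-thin}.

    By \eqref{eq-interpolate}, \eqref{eq-thin} and Theorem \ref{thm:main1}, $\mu'_n(t)\leq3^d\mu_n(s)^{t/s}\to0$. Thus $s'_*\leq s\delta'/\delta$, and letting $s\downarrow s_*(p)$ proves (2). In particular, $s_*$ is non-decreasing.

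    For (3), let $s>s_*(p)$ and choose $n$ with $\mu_n(s)<c_0$. For fixed $n$ and $s$, the quantity $\mu_n(s)$ is a polynomial in the retention probability. The inequality therefore persists in a neighbourhood of $p$, and by Theorem \ref{thm:main1} we have $s_*\leq s$ there. Together with monotonicity, this proves (3).

    For (1), let $p<p_c$. By the coupling above, $E$ is almost surely totally disconnected. Suppose that $\mu_n(s)\not\to0$ for some $s>0$. As in the proof of Theorem \ref{thm:main1}, almost surely on non-extinction there is then no $\tau>0$ for which all surrounded cubes are $\tau$-light. This contradicts Proposition \ref{prop-light}, so $s_*(p)=0$. If $p>p_c$, then $E$ contains a non-degenerate continuum with positive probability, so $s_*(p)\geq1$ by Theorem \ref{thm:main1}. By (3), also $s_*(p_c)\geq1$.

    The final statements follow from (1) and (2), since $\delta$ is strictly increasing.
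\end{proof}

Part (1) also recovers the known fact that $E(p_c)$ fails to be totally disconnected with positive probability \cite{CCD,BromanCamia}.

\begin{proof}[Proof of Theorem \ref{thm:main3}]
    Let $d=2$ and $\eps=1-p$. Fix $0<\theta<\frac12$, and let $a$, $q_0$ and $A$ be as in Section \ref{sec-many}. We take $m$ large depending on $\theta$ and $N$, and then $\eps$ small depending on $\theta$, $N$ and $m$.

    \emph{The upper bound.} Let $u_0\in\cP_0$ equal $0$ at the vertices of $Q_0$ and $1$ at all other vertices. Given $u_j\in\cP_{jm}$, define $u_{j+1}$ as follows. For each $P\in\E_{jm}(3Q_0)$, if exactly one square $H\in\cH(P)$ is discarded and this square is central, insert $\varphi^+$ at $H$. Otherwise leave the function unchanged on $P$. All the functions $u_j$ equal $0$ on $Q_0$ and $1$ on $\partial(3Q_0)$. Let
    \begin{equation*}
        e_j=\sum_{P\in\E_{jm}(3Q_0)}\int_P|\nabla u_j|^2.
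    \end{equation*}
    In passing from $e_j$ to $e_{j+1}$, the contribution of a square $P$ with no insertion does not increase. By \eqref{eq-plus}, an insertion at $H$ decreases it by at least $(\kappa-\theta)\int_H|\nabla u_j|^2$. Given the marks up to level $jm$, each central $H\in\cH(P)$ receives an insertion with probability $\eps(1-\eps)^{B-1}$. By \eqref{eq-central} and our choice of $m$ and $\eps$,
    \begin{equation*}
        \EE e_{j+1}\leq\big(1-(\kappa-\theta)(m-2A)\eps(1-\eps)^{B-1}\big)\EE e_j\leq e^{-(\kappa-2\theta)m\eps}\,\EE e_j.
    \end{equation*}
    Lemma \ref{lemma-energy} gives $\mu_n(2)\leq6e_0e^{-(\kappa-2\theta)\eps n}$ whenever $m$ divides $n$.

    Let $t=2-(\kappa-3\theta)\eps/\log N$. By \eqref{eq-interpolate} with $s=2$, we have $\mu_n(t)\leq9\mu_n(2)^{t/2}e^{(\kappa-3\theta)\eps n}$. For small $\eps$ this tends to zero along the multiples of $m$. By Theorem \ref{thm:main1},
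    \begin{equation*}
        s_*(p)\leq2-(\kappa-3\theta)\frac{\eps}{\log N}.
    \end{equation*}

    \emph{The lower bound.} Let $q=2+(\kappa+2\theta)\eps/\log N$, which is at most $q_0$ for small $\eps$. Condition on the event $G$ of Lemma \ref{lemma-fat}. On $\Sigma$, let $v_0(x_1,x_2)=\min\{1,\max\{0,x_2\}\}$. Obtain $v_{j+1}$ from $v_j$ by applying Lemma \ref{lemma-flatten} to the defects of the squares in $\F_j$. By induction, $v_j\in\cP_{jm}$ is constant on each square in $\D_{jm}(\Sigma)\setminus\F_j$, equals $0$ for $x_2\leq0$, and equals $1$ for $x_2\geq1$. Put $I_j=\int_\Sigma|\nabla v_j|^q$, so that $I_0=1$.

    Condition also on the defects in the generations before $j$, which determine $v_j$. We estimate the expected total of each of the three types of terms $X_P$, using Lemma \ref{lemma-fat}(2). Central squares have depth less than $m$, so by \eqref{eq-central} the first type contributes at most
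    \begin{equation*}
        (\kappa+\theta)\frac{m\eps}{1-C_1\eps}I_j.
    \end{equation*}
    The squares $3P$ cover almost every point at most nine times, so by \eqref{eq-noncentral} the second type contributes at most $36CC_1A\eps I_j$. The probability that $P$ and one of its neighbours both have a defect is at most $8(4C_1B\eps)^2$. So the third type contributes at most $C'\eps^2I_j$, where $C'$ depends only on $N$ and $m$.

    We take $m$ so large that $36CC_1A\leq\theta m/2$. For small $\eps$, the three contributions then add up to at most $(\kappa+2\theta)m\eps I_j$. It follows that
    \begin{equation*}
        \EE[I_j\mid G]\leq e^{(\kappa+2\theta)\eps jm}=N^{jm(q-2)}.
    \end{equation*}
    By Markov's inequality, with probability at least $\frac14$ the event $G$ occurs and $I_j\leq2N^{jm(q-2)}$. In that case Lemma \ref{lemma-energy} gives $M_{s,jm}(Q_0)\geq\frac1{12}$ for $s=q/(q-1)$. Thus $\mu_{jm}(s)\geq\frac1{48}$ for all $j$, and Theorem \ref{thm:main1} yields
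    \begin{equation*}
        s_*(p)\geq\frac q{q-1}\geq4-q=2-(\kappa+2\theta)\frac\eps{\log N}.
    \end{equation*}
    Since $\theta$ was arbitrary, the expansion for $d=2$ follows.

    Finally, let $d\geq2$. By Theorem \ref{thm:main2}(2), the ratio $s_*(p)/\delta(p)$ is at least its planar value, which is $1-O(\eps)$. By Theorem \ref{thm:main1} it is at most one. Since $d-\delta(p)$ is comparable to $\eps$, so is $d-s_*(p)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AEP}
R.~Anttila, S.~Eriksson-Bique, and A.~Py\"or\"al\"a.
\newblock Quasisymmetric mappings on two variants of fractal percolation.
\newblock arXiv:2510.06900, 2025.

\bibitem{BBE}
R.~Balka, Z.~Buczolich, and M.~Elekes.
\newblock A new fractal dimension: the topological {H}ausdorff dimension.
\newblock {\em Adv. Math.}, 274:881--927, 2015.

\bibitem{BHL}
I.~Binder, H.~Hakobyan, and W.-B. Li.
\newblock Conformal dimension of the {B}rownian graph.
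\newblock {\em Duke Math. J.}, 174, 2025.

\bibitem{BishopTyson}
C.~J. Bishop and J.~T. Tyson.
\newblock Locally minimal sets for conformal dimension.
\newblock {\em Ann. Acad. Sci. Fenn. Math.}, 26(2):361--373, 2001.

\bibitem{BromanCamia}
E.~I. Broman and F.~Camia.
\newblock Universal behavior of connectivity properties in fractal percolation models.
\newblock {\em Electron. J. Probab.}, 15:1394--1414, 2010.

\bibitem{Carrasco}
M.~Carrasco~Piaggio.
\newblock On the conformal gauge of a compact metric space.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 46(3):495--548, 2013.

\bibitem{CCD}
J.~T. Chayes, L.~Chayes, and R.~Durrett.
\newblock Connectivity properties of {M}andelbrot's percolation process.
\newblock {\em Probab. Theory Related Fields}, 77(3):307--324, 1988.

\bibitem{EB}
S.~Eriksson-Bique.
\newblock Equality of different definitions of conformal dimension for quasiself-similar and {CLP} spaces.
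\newblock {\em Ann. Fenn. Math.}, 49(2):405--436, 2024.

\bibitem{FMT}
J.~M. Fraser, J.~J. Miao, and S.~Troscheit.
\newblock The {A}ssouad dimension of randomly generated fractals.
\newblock {\em Ergodic Theory Dynam. Systems}, 38(3):982--1011, 2018.

\bibitem{FT}
J.~M. Fraser and J.~T. Tyson.
\newblock Sobolev and quasiconformal distortion of intermediate dimension with applications to conformal dimension.
\newblock arXiv:2505.10525, 2025.

\bibitem{Hawkes}
J.~Hawkes.
\newblock Trees generated by a simple branching process.
\newblock {\em J. London Math. Soc. (2)}, 24(2):373--384, 1981.

\bibitem{KeithLaakso}
S.~Keith and T.~Laakso.
\newblock Conformal {A}ssouad dimension and modulus.
\newblock {\em Geom. Funct. Anal.}, 14(6):1278--1321, 2004.

\bibitem{Kigami}
J.~Kigami.
\newblock {\em Geometry and analysis of metric spaces via weighted partitions}, volume 2265 of {\em Lecture Notes in Mathematics}.
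\newblock Springer, Cham, 2020.

\bibitem{KT}
I.~Kolossv\'ary and S.~Troscheit.
\newblock Recent progress on fractal percolation.
\newblock arXiv:2508.08150, 2025.

\bibitem{Kovalev}
L.~V. Kovalev.
\newblock Conformal dimension does not assume values between zero and one.
\newblock {\em Duke Math. J.}, 134(1):1--13, 2006.

\bibitem{LyonsPeres}
R.~Lyons and Y.~Peres.
\newblock {\em Probability on trees and networks}.
\newblock Cambridge University Press, New York, 2016.

\bibitem{MackayTyson}
J.~M. Mackay and J.~T. Tyson.
\newblock {\em Conformal dimension: theory and application}, volume~54 of {\em University Lecture Series}.
\newblock American Mathematical Society, Providence, RI, 2010.

\bibitem{MT1}
J.~Miller and Y.~Tian.
\newblock The conformal dimension of the {B}rownian sphere is two.
\newblock arXiv:2603.24473, 2026.

\bibitem{MT2}
J.~Miller and Y.~Tian.
\newblock The conformal dimension of the {B}rownian tree is one.
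\newblock arXiv:2604.25769, 2026.

\bibitem{Murugan}
M.~Murugan.
\newblock Conformal {A}ssouad dimension as the critical exponent for combinatorial modulus.
\newblock {\em Ann. Fenn. Math.}, 48(2):453--491, 2023.

\bibitem{PakesDekking}
A.~G. Pakes and F.~M. Dekking.
\newblock On family trees and subtrees of simple branching processes.
\newblock {\em J. Theoret. Probab.}, 4(2):353--369, 1991.

\bibitem{Pansu}
P.~Pansu.
\newblock Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative.
\newblock {\em Ann. Acad. Sci. Fenn. Ser. A I Math.}, 14(2):177--212, 1989.

\bibitem{PolyaSzego}
G.~P\'olya and G.~Szeg\H{o}.
\newblock {\em Isoperimetric inequalities in mathematical physics}, volume~27 of {\em Annals of Mathematics Studies}.
\newblock Princeton University Press, Princeton, NJ, 1951.

\bibitem{RS}
E.~Rossi and V.~Suomala.
\newblock Fractal percolation and quasisymmetric mappings.
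\newblock {\em Int. Math. Res. Not. IMRN}, (10):7372--7393, 2021.

\end{thebibliography}

\end{document}
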